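\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\mumax}{\mu_{\max}}
\newcommand{\mumin}{\mu_{\min}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\capa}{cap}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\prt}[1]{\par\medskip\noindent\textbf{(#1)}\enspace}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

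\title[Tensor Products and the Semistable Retract]
{Bost's Tensor Product Conjecture\\ And the Semistable Retract\\ For General Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

\prt{0.1} Let $k$ be a number field with ring of integers $\cO$. By a \emph{lattice} we mean a finitely generated projective $\cO$-module with an inner product at each archimedean place, that is, a Hermitian vector bundle on $\operatorname{Spec}\cO$. A non-zero lattice $L$ has a \emph{slope} $\mu(L)$, which for $k=\Q$ is $-\log\covol(L)/\rk L$. Let $\mumax(L)$ be the largest slope of a non-zero sublattice. Then $L$ is \emph{semistable} if $\mumax(L)=\mu(L)$. Stuhler \cite{St} and Grayson \cite{G} introduced these notions for use in reduction theory, and showed that every lattice has a canonical flag with semistable quotients. Bost \cite{B} made them a tool of Diophantine geometry.

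On a complex projective curve, the tensor product of two semistable vector bundles is semistable \cite{N-S} \cite{R-R}. The same holds for multifiltered vector spaces in characteristic zero \cite{F-W} \cite{T}. In 1997 Bost conjectured that it holds for lattices (see \cite{B-C}). Equivalently, for lattices $E$ and $F$ of ranks $m$ and $n$, the non-negative number
\[
\mumax(E\otimes F)-\mumax(E)-\mumax(F) \tag{0.1.1}
\]
should always be zero.

Upper bounds for (0.1.1), growing logarithmically with the ranks, were found by Bost and K\"unnemann \cite{B-K}, Chen \cite{C}, Andr\'e \cite{An}, Gaudron and R\'emond \cite{G-R}, and Bost and Chen \cite{B-C}. The best general bound known to us is that of \cite{B-C}, namely $\frac12\sum_{j=2}^{\min(m,n)}1/j$. The conjecture itself is proved in \cite{B-C} when $mn\le9$. For lattices whose automorphism groups act without multiplicities, see \cite{C-N} and \cite{Re}. As far as we know, the general case has remained open even for $k=\Q$.

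\prt{0.2} In this paper we prove the conjecture, for every number field and in all ranks. Our main result, Theorem~5.3, is that \emph{the tensor product of two semistable lattices is semistable}. For $k=\Q$ it comes to the following statement: if no sublattice of $E$ or of $F$ has covolume less than~1, then no sublattice of $E\otimes F$ does.

It follows that the canonical flag of any tensor product is the tensor product of the canonical flags, and in particular that (0.1.1) vanishes (Theorem~5.4). As an application we obtain a sharp gap theorem for integer tensors~(6.1). If the orbit of $T\in\Z^{n_1}\otimes\dots\otimes\Z^{n_s}$ under $\prod_i\SL_{n_i}(\R)$ does not have $0$ in its closure, then every point of the orbit has squared length at least $\max_i n_i$.

\prt{0.3} Our setting resembles Ash and McConnell's description \cite{A-M} of the well-rounded retraction. They move a lattice into a retract $W$, compact modulo the arithmetic group, by scaling the orthogonal pieces of a flag which the lattice itself determines. They identify this scaling with the geodesic action. The part of the symmetric space near the Borel--Serre face of a flag $\F$ lands in a subset $W_\F$ of $W$, and $W_\F$ is governed by the retracts of lower rank.

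A similar picture holds with the canonical flag in place of their flag of successive minima. The retract $W$ is then the semistable set of Stuhler and Grayson. We use two features of this semistable picture.

The first is the family of sets $W_\F$. Let $E$ and $F$ vary over their retracts, and maximize $\mumax(E\otimes F)$. If the maximum occurs with $E$ or $F$ in a proper $W_\F$, the problem drops to lower rank. If not, we may differentiate. We find that a sublattice $M\subseteq E\otimes F$ of largest slope is \emph{balanced}, meaning that both partial traces of the orthogonal projection onto $M$ are scalar.

The second is the infinitesimal generator of the orthogonal scaling. This is a self-adjoint operator $S_L$ attached to each lattice $L$, which we call the \emph{slope operator}. It bounds the degrees of all sublattices of $L$ at once, by an expression linear in their orthogonal projections.

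The new step is to apply the slope operator to $E\otimes F^{\otimes b}$ for large $b$. Suppose that $M$ is balanced and $\mu(M)>\mu(E)+\mu(F)$. The factor $E$ can be paired with any of the $b$ factors $F$, so $M$ gives $b$ sublattices of $E\otimes F^{\otimes b}$. Each of them forces the operator
\[
S_{E\otimes F^{\otimes b}}-I\otimes S_{F^{\otimes b}} \tag{0.3.1}
\]
to have a component of fixed size in a certain direction. Because $M$ is balanced, these $b$ directions are mutually orthogonal, so (0.3.1) has norm at least a constant times $\sqrt b$. But we show that its norm is bounded in terms of $E$ alone. We never need to know whether $F^{\otimes b}$ is semistable.

Several of these steps have precedents. Shapira and Weiss \cite{S-W} proposed bounding a function on the semistable lattices by treating interior maxima and boundary points separately, and Regev and Stephens-Davidowitz \cite{R-S} proved their reverse Minkowski theorem in this way. The balanced condition is the critical point condition of Kempf and Ness \cite{K-N}. Thus our first step is a metric counterpart of the reductions by geometric invariant theory in \cite{R-R}, \cite{T}, \cite{C}, and \cite{B-C}. Pairing one tensor factor with each of many others is the arrangement used in port-based teleportation \cite{I-H}, and our estimate for (0.3.1) was suggested by the method of bounded differences in probability.

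The paper is arranged as follows. Section~1 recalls degrees and canonical flags. Section~2 describes the retract, the sets $W_\F$, and the slope operator. The facts in these two sections are known, but we prove most of them in the form we need. Section~3 gives two estimates for the slope operator. Section~4, on balanced sublattices, contains the central argument. In Section~5 we prove the main theorems, and in Section~6 we draw some consequences.

\prt{0.4} Our result concerns tensor products. For exterior powers it gives a bound independent of the rank, but does not give semistability; see~(6.2).

The argument is the same for every $k$, and the reader will lose little by taking $k=\Q$. Parts (1.5), (2.5), and (4.3) illustrate that case.

\section*{Section 1---Background on Lattices and Slopes}

This section fixes our conventions. The facts quoted without proof in (1.2) and (1.3) are standard; see \cite{St}, \cite{G}, and \cite{B-C}.

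\prt{1.1} Let $d=[k:\Q]$. For an archimedean place $v$, let $d_v=[k_v:\R]$, so that $\sum_v d_v=d$. A \emph{lattice} is a finitely generated projective $\cO$-module $L$ together with a positive-definite inner product on each $L_v=L\otimes_\cO k_v$. The product is symmetric when $k_v=\R$ and Hermitian when $k_v=\C$. Its norm is written $\|\cdot\|_v$.

A \emph{sublattice} $M\subseteq L$ is any $\cO$-submodule, with the restricted products. It is \emph{primitive} if $L/M$ is torsion-free. In that case we make $L/M$ a lattice by identifying $(L/M)_v$ with the orthogonal complement of $M_v$, and we call it a \emph{quotient} of $L$. Every sublattice has finite index in a unique primitive one, its \emph{primitive closure}. A \emph{contraction} is an $\cO$-linear map of lattices whose operator norm is at most~1 at every $v$.

The module $E\otimes F=E\otimes_\cO F$ is a lattice under $\langle x\otimes y,x'\otimes y'\rangle=\langle x,x'\rangle\langle y,y'\rangle$. On an exterior power we use the product for which $\|x_1\wedge\dots\wedge x_q\|_v^2$ is the Gram determinant of the $x_i$.

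\prt{1.2} Let $L$ have rank $n\ge1$. Choose $x_1,\dots,x_n\in L$ independent over $k$, and let $N=\bigoplus_i\cO x_i$. The \emph{degree} and \emph{slope} of $L$ are
\[
\deg L=\frac1d\Bigl(\log[L:N]-\sum_v d_v\log\|x_1\wedge\dots\wedge x_n\|_v\Bigr),
\qquad \mu(L)=\frac{\deg L}{n}. \tag{1.2.1}
\]
By the product formula, they do not depend on the $x_i$. We set $\deg0=0$. Multiplying all the norms by $e^t$ lowers the slope of every non-zero sublattice by $t$. We will use four further properties.
\begin{enumerate}
\item[(a)] If $M\subseteq L$ is primitive, then $\deg L=\deg M+\deg L/M$.
\item[(b)] If $L\to L'$ is an injective contraction and $\rk L=\rk L'$, then $\deg L\le\deg L'$.
\item[(c)] We have $\mu(E\otimes F)=\mu(E)+\mu(F)$. If $E'\subseteq E$ is primitive, then $E'\otimes F$ is a primitive sublattice of $E\otimes F$, with quotient isometric to $(E/E')\otimes F$.
\item[(d)] For each $t\in\R$, a lattice has only finitely many sublattices of degree at least $t$.
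\end{enumerate}

\prt{1.3} Let $\mumax(L)$ be the largest slope of a non-zero sublattice of $L$, and $\mumin(L)$ the smallest slope of a non-zero quotient. We set $\mumax(0)=-\infty$ and $\mumin(0)=+\infty$. A lattice $L\ne0$ is \emph{semistable} if $\mumax(L)=\mu(L)$. By (b), it is enough to test primitive sublattices. By (a), an equivalent condition is $\mumin(L)=\mu(L)$.

A \emph{flag} in $L$ is a chain $\F=\{0=L_0\subsetneq L_1\subsetneq\dots\subsetneq L_l=L\}$ of primitive sublattices. It is \emph{proper} if $l\ge2$.

\begin{theorem}[Stuhler, Grayson]
Every lattice $L\ne0$ has a unique flag whose quotients $L_j/L_{j-1}$ are semistable and have strictly decreasing slopes $\mu_1>\dots>\mu_l$.
\end{theorem}

This is the \emph{canonical flag}, or Harder--Narasimhan filtration. For $t\in\R$, let $L^{>t}$ be the largest $L_j$ with $\mu_j>t$, or $0$ if there is none.

\prt{1.4} The next lemma will be used many times.

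\begin{lemma}
\textup{(i)} If there is a non-zero contraction $L\to L'$, then $\mumin(L)\le\mumax(L')$.

\textup{(ii)} If $M\subseteq L$ is primitive, then
\begin{align*}
\mumax(L)&\le\max\{\mumax(M),\,\mumax(L/M)\},\\
\mumin(L)&\ge\min\{\mumin(M),\,\mumin(L/M)\}.
\end{align*}
\end{lemma}

\begin{proof}
A contraction $\varphi$ induces a bijective contraction $L/\ker\varphi\to\varphi(L)$. So (i) follows from (1.2)(b).

Let $N\subseteq L$ be a sublattice. Then $N\cap M$ is primitive in $N$, and $N/(N\cap M)\to L/M$ is an injective contraction. By (a) and (b), $\deg N$ is at most the degree of $N\cap M$ plus the degree of the image of $N$ in $L/M$. This gives the first inequality of (ii).

Let $Q$ be a quotient of $L$, and let $Q'$ be the primitive closure of the image of $M$ in $Q$. A quotient of $M$ of the same rank as $Q'$ maps to $Q'$ by an injective contraction, and $Q/Q'$ is a quotient of $L/M$. Now (a) and (b) give the second inequality.
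\end{proof}

By (ii), a lattice is semistable if it has a flag whose quotients are all semistable of the same slope. Applying (ii) to the canonical flag, we find that $\mumax(L)=\mu_1$, and that
\[
\mumin(L^{>t})>t\ge\mumax(L/L^{>t})\qquad\text{for all }t\in\R. \tag{1.4.1}
\]

\prt{1.5} \emph{Example of $k=\Q$.} Here a lattice is a discrete subgroup of a Euclidean space, and $\deg L=-\log\covol(L)$, where the covolume is taken in the span of $L$. A lattice of covolume~1 is semistable when all its sublattices have covolume at least~1. Such lattices are called stable in \cite{S-W} and \cite{R-S}. An integral unimodular lattice is semistable, since the Gram determinants of its sublattices are positive integers. This property passes to tensor products, but a general semistable lattice has no such integrality.

\section*{Section 2---The Semistable Retract. The Sets $W_\F$}

We now set up the analogues, for the canonical flag, of the constructions in Sections~3, 4, and~6 of \cite{A-M}. We keep the letters $X$, $W$, $W_\F$, and $r_t$ used there. The underlying reduction theory is that of \cite{St} and \cite{G}.

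\prt{2.1} Fix a projective $\cO$-module $\cP$ of rank $n\ge1$. Let $X=X(\cP)$ be the space of all lattice structures of degree~0 on $\cP$, with its topology as a set of tuples of inner products. This is the symmetric space of \cite{A-M}. We normalize a lattice in its homothety class by its degree, where they use its shortest vector.

\begin{definition}
The \emph{semistable retract} $W=W(\cP)$ is the set of semistable points of $X$.
\end{definition}

Call two lattice structures on one module \emph{$\varepsilon$-close} if the ratios of their norms lie in $[e^{-\varepsilon},e^{\varepsilon}]$ at every place. By (1.2.1), the two slopes of any non-zero submodule then differ by at most $\varepsilon$. Hence $\mumax$ is continuous, and $W$ is closed in $X$. Since the inner products on $E\otimes F$ vary continuously with those on $E$ and $F$, the function $\mumax(E\otimes F)$ is continuous too.

\prt{2.2} We need the compactness of the retract in the following form.

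\begin{proposition}
Every sequence of semistable lattices of rank $n$ and degree $0$ has a subsequence which is isometric, term by term, to a convergent sequence in $W(\cP)$ for some $\cP$.
\end{proposition}

\begin{proof}
Let $L$ be a term of the sequence. View it as a $\Z$-lattice of rank $dn$ in $\bigoplus_v L_v$, with the norm $|x|^2=\sum_v d_v\|x\|_v^2$. By (1.2.1) its covolume is $\covol(\cO)^ne^{-d\deg L}=\covol(\cO)^n$. For $0\ne x\in L$, semistability gives $\deg(\cO x)\le0$. That is, $\prod_v\|x\|_v^{d_v}\ge1$, and so $|x|\ge1$. By Minkowski's second theorem, all $dn$ successive minima are bounded by a number $B\ge1$ depending only on $k$ and $n$.

We may therefore choose $x_1,\dots,x_n\in L$, independent over $k$, with $\|x_i\|_v\le B$ for all $i$ and $v$. Let $N=\bigoplus_i\cO x_i$ and $a_v=\|x_1\wedge\dots\wedge x_n\|_v$. We have $a_v\le B^n$, and $\deg L=0$ says that $\prod_v a_v^{d_v}=[L:N]\ge1$. It follows that $[L:N]\le B^{dn}$ and $a_v\ge B^{-dn}$.

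Use the $x_i$ to identify $L\otimes_\cO k$ with $k^n$. Then $L$ becomes one of the finitely many modules containing $\cO^n$ with index at most $B^{dn}$. The Gram matrices of the $x_i$ have bounded entries and have determinants bounded away from~0, so they lie in a compact set of positive-definite matrices. Pass to a subsequence on which the module is constant and the Gram matrices converge. The limit has degree~0 and is semistable, by (2.1).
\end{proof}

\prt{2.3} Let $\F=\{L_j\}$ be a flag of primitive submodules of $\cP$.

\begin{definition}
$W_\F$ is the set of points of $W$ at which $\deg L_j=0$ for all $j$.
\end{definition}

The next proposition says that $W_\F$ is made from retracts of lower rank, and that these sets cover the frontier of $W$.

\begin{proposition}
\textup{(i)} A point of $X$ lies in $W_\F$ if and only if every $L_j/L_{j-1}$ is semistable of degree~$0$.

\textup{(ii)} A point of $W$ which lies in $W_\F$ for no proper flag $\F$ is an interior point of $W$ in $X$.
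\end{proposition}

\begin{proof}
At a point of $W_\F$, each $L_j\ne0$ is semistable of degree~0, so $\mumin(L_j)=0$. Its quotient $L_j/L_{j-1}$ then has degree~0 and has $\mumin\ge0$, so it is semistable. The converse follows from Lemma~1.4(ii).

At a point as in (ii), every primitive sublattice other than $0$ and $\cP$ has negative degree. By (1.2)(d), there is an $\varepsilon>0$ such that all these sublattices have slope at most $-\varepsilon$. Every $\varepsilon$-close point of $X$ is then semistable.
\end{proof}

\prt{2.4} Let $L\ne0$ be any lattice, with canonical flag $\F=\{L_j\}$ and slopes $\mu_1>\dots>\mu_l$. At a place $v$, let $\check L_j$ be the orthogonal complement of $(L_{j-1})_v$ in $(L_j)_v$. Then $L_v$ is the orthogonal sum of the $\check L_j$. The maps which act on each $\check L_j$ by a positive scalar form, up to homothety, the orthogonal scaling group of \cite[(3.6)]{A-M}. We single out a one-parameter subgroup.

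\begin{definition}
The \emph{slope operator} $S_{L,v}$ is the self-adjoint operator on $L_v$ which acts on $\check L_j$ by the scalar $\mu_j$. For $t\in\R$, let $r_t(L)$ be the module $L$ with the norms $x\mapsto\|\exp(tS_{L,v})x\|_v$.
\end{definition}

Traces will always be taken over $k_v$. By (1.2)(a),
\[
\tr S_{L,v}=\deg L. \tag{2.4.1}
\]

In $r_t(L)$, the norms of $L_j/L_{j-1}$ have been multiplied by $e^{t\mu_j}$. This quotient is still semistable, and its slope is now $(1-t)\mu_j$. Thus $r_t$ maps $X$ to itself and fixes $W$ pointwise. By Proposition~2.3(i), $r_1$ carries every lattice with canonical flag $\F$ into $W_\F$. This is the counterpart of \cite[(6.2)]{A-M}.

\prt{2.5} \emph{Example of $\GL_2(\Z)$.} Identify $X$ with the upper half-plane, letting $z=x+iy$ stand for the lattice $y^{-1/2}(\Z+\Z z)\subset\C$. Then $W$ is the complement of the $\SL_2(\Z)$-translates of the region $y>1$. In that region the canonical flag $\F$ is given by the vector $y^{-1/2}$, and the slope operator has eigenvalues $\pm\frac12\log y$. We have $r_t(x+iy)=x+iy^{1-t}$, and $W_\F$ is the line $y=1$.

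\section*{Section 3---Two Estimates for the Slope Operator}

We show that the slope operator controls the degrees of all sublattices (3.1), and that it changes by a bounded amount when we tensor with a fixed lattice (3.3).

From now on we fix one archimedean place $v$, and we write $S_L$ for $S_{L,v}$. For a sublattice $M\subseteq L$, let $\pi_M$ be the orthogonal projection of $L_v$ onto $M_v$. For self-adjoint operators, $A\le A'$ means that $A'-A$ is positive semi-definite.

\prt{3.1} Let $L$ have canonical flag $\{L_j\}$ and slopes $\mu_j$. For a sublattice $M$, let $q_j=\rk(M\cap L_j)$, and define the \emph{weight} of $M$ by
\[
w(M)=\sum_{j=1}^l\mu_j\,(q_j-q_{j-1}).
\]

\begin{lemma}
For every sublattice $M\subseteq L$, we have $\deg M\le w(M)\le\tr(\pi_MS_L)$.
\end{lemma}

\begin{proof}
The sublattices $M\cap L_j$ are primitive in $M$. The natural map
\[
(M\cap L_j)/(M\cap L_{j-1})\longrightarrow L_j/L_{j-1}
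\]
is an injective contraction, and its target is semistable of slope $\mu_j$. By (1.2)(b), its source has degree at most $\mu_j(q_j-q_{j-1})$. Summing over $j$ gives the first inequality.

For the second, summation by parts gives
\[
w(M)=\mu_l\rk M+\sum_{j<l}(\mu_j-\mu_{j+1})\,q_j,
\qquad
S_L=\mu_lI+\sum_{j<l}(\mu_j-\mu_{j+1})\,\pi_{L_j}.
\]
The coefficients $\mu_j-\mu_{j+1}$ are positive, so it is enough to check that $q_j\le\tr(\pi_M\pi_{L_j})$. This trace equals $\sum_i\|\pi_{L_j}u_i\|_v^2$ for any orthonormal basis $\{u_i\}$ of $M_v$. We may choose the basis so that $q_j$ of its members lie in $(L_j)_v$.
\end{proof}

\prt{3.2} We next record a crude form of the conjecture. What matters is that the error does not depend on the second factor.

\begin{lemma}
For every lattice $E\ne0$ there is a constant $c=c(E)\ge0$ such that, for all lattices $G$,
\[
\mumax(E\otimes G)\le\mumax(G)+c,\qquad \mumin(E\otimes G)\ge\mumin(G)-c.
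\]
\end{lemma}

\begin{proof}
Choose a flag in $E$ whose quotients $J_1,\dots,J_m$ have rank one, and let $c=\max_i|\deg J_i|$. We may assume $G\ne0$. By (1.2)(c), $E\otimes G$ has a flag with quotients $J_i\otimes G$. Since $J_i$ is an invertible module, every sublattice or quotient of $J_i\otimes G$ is obtained from one of $G$ by tensoring with $J_i$. This operation adds $\deg J_i$ to the slope. Now apply Lemma~1.4(ii).
\end{proof}

\prt{3.3} Lemma~3.2 mentions only the extreme slopes. It nevertheless forces the canonical flag of $E\otimes G$ to interlace with the flag coming from $G$, and so it controls the whole slope operator.

\begin{proposition}
Let $E$ and $c$ be as in Lemma~\textup{3.2}. For every lattice $G\ne0$,
\[
-cI\le S_{E\otimes G}-I\otimes S_G\le cI.
\]
\end{proposition}

\begin{proof}
Let $H=E\otimes G$ and $t\in\R$. By (1.4.1) and Lemma~3.2,
\begin{gather*}
\mumin(H^{>t+c})>t+c\ge\mumax\bigl(E\otimes(G/G^{>t})\bigr),\\
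\mumin(E\otimes G^{>t+c})>t\ge\mumax(H/H^{>t}).
\end{gather*}
By Lemma~1.4(i), the natural contractions $H^{>t+c}\to E\otimes(G/G^{>t})$ and $E\otimes G^{>t+c}\to H/H^{>t}$ must both vanish. In other words,
\[
H^{>t+c}\subseteq E\otimes G^{>t}
\qquad\text{and}\qquad
E\otimes G^{>t+c}\subseteq H^{>t}. \tag{3.3.1}
\]

For a self-adjoint operator $A$, let $p_t(A)$ be the orthogonal projection onto the sum of its eigenspaces with eigenvalue greater than $t$. If $t_0$ is less than all the eigenvalues, then
\[
A=t_0I+\int_{t_0}^{\infty}p_t(A)\,dt,
\]
as one checks on each eigenspace. So if $p_t(A)\le p_t(A')$ for all $t$, then $A\le A'$. The operators need not commute.

The image of $p_t(S_H-cI)$ is $(H^{>t+c})_v$, and the image of $p_t(I\otimes S_G)$ is $(E\otimes G^{>t})_v$. The first inclusion in (3.3.1) therefore gives $S_H-cI\le I\otimes S_G$. In the same way, the second gives $I\otimes S_G-cI\le S_H$.
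\end{proof}

\section*{Section 4---Balanced Sublattices}

In this section we prove the exact slope inequality for a special class of sublattices of $E\otimes F$. The lattices $E$ and $F$ are arbitrary, of ranks $m,n\ge1$. They need not be semistable.

\prt{4.1} The \emph{partial traces} of an operator on $E_v\otimes F_v$ are defined by linearity from
\[
\tr_E(A\otimes B)=(\tr A)\,B,\qquad \tr_F(A\otimes B)=(\tr B)\,A.
\]
They carry self-adjoint operators to self-adjoint operators, and they satisfy
\[
\tr\bigl(R\,(I\otimes B)\bigr)=\tr\bigl((\tr_ER)\,B\bigr),\qquad
\tr\bigl(R\,(A\otimes I)\bigr)=\tr\bigl((\tr_FR)\,A\bigr). \tag{4.1.1}
\]
The same definitions apply to any one factor of a longer tensor product. By (4.1.1), if $R$ has partial trace zero over some factor, and $R'$ acts as the identity on that factor, then $\tr(RR')=0$.

Let $M\subseteq E\otimes F$ be a non-zero sublattice. Put
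\[
\theta=\frac{\rk M}{mn},\qquad R_M=\pi_M-\theta I.
\]
Then $\tr R_M=0$ and $\tr R_M^2=mn\,\theta(1-\theta)$.

\begin{definition}
$M$ is \emph{balanced} (at $v$) if $\tr_ER_M=0$ and $\tr_FR_M=0$.
\end{definition}

\prt{4.2} We can now carry out the argument sketched in (0.3).

\begin{proposition}
If $M\subseteq E\otimes F$ is balanced, then $\mu(M)\le\mu(E)+\mu(F)$.
\end{proposition}

\begin{proof}
Let $\delta=\mu(M)-\mu(E)-\mu(F)$. Fix an integer $b\ge1$, and put
\[
G=F^{\otimes b},\qquad H=E\otimes G,\qquad D=S_H-I\otimes S_G.
\]
Let $\tau=\tr/(mn^b)$ be the normalized trace on operators on $H_v$. By Proposition~3.3,
\[
\tau(D^2)\le c^2, \tag{4.2.1}
\]
where $c=c(E)$ is independent of $b$.

Let $M_1=M\otimes F^{\otimes(b-1)}\subseteq H$. For $i=2,\dots,b$, let $M_i$ be the image of $M_1$ under the isometry of $H$ that exchanges the first and $i$-th factors $F$. Each $M_i$ has rank $\theta mn^b$, and by (1.2)(c) its slope is
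\[
\mu(M)+(b-1)\mu(F)=\mu(H)+\delta.
\]
Let $R_i=\pi_{M_i}-\theta I$. This operator acts as $R_M$ on the factor $E_v$ and the $i$-th factor $F_v$, and as the identity on the remaining factors.

Lemma~3.1 gives $\tau(\pi_{M_i}S_H)\ge\theta\,(\mu(H)+\delta)$, while (2.4.1) gives $\tau(S_H)=\mu(H)$. Hence $\tau(R_iS_H)\ge\theta\delta$. Since $\tr_ER_M=0$, the partial trace of $R_i$ over $E_v$ is zero, and so $\tau(R_i(I\otimes S_G))=0$. Therefore
\[
\tau(R_iD)\ge\theta\delta\qquad(i=1,\dots,b). \tag{4.2.2}
\]

Since $\tr_FR_M=0$, the partial trace of $R_i$ over the $i$-th factor $F_v$ is zero. For $j\ne i$, the operator $R_j$ acts as the identity on that factor, so $\tau(R_iR_j)=0$. Also $\tau(R_i^2)=\theta(1-\theta)$. Thus $R=R_1+\dots+R_b$ satisfies
\[
\tau(R^2)=b\,\theta(1-\theta). \tag{4.2.3}
\]

The form $\tau(AA')$ is an inner product on the real vector space of self-adjoint operators. Sum (4.2.2) over $i$, and apply the Cauchy--Schwarz inequality with (4.2.1) and (4.2.3). We obtain
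\[
b\,\theta\delta\le\tau(RD)\le\tau(R^2)^{1/2}\,\tau(D^2)^{1/2}\le c\sqrt{b\,\theta(1-\theta)}.
\]
Here $\theta>0$, and $\theta$, $\delta$, and $c$ do not depend on $b$. Dividing by $b$ and letting $b\to\infty$, we conclude that $\delta\le0$.
\end{proof}

\begin{remark}
The two halves of the balanced condition do different jobs. The vanishing of $\tr_ER_M$ removes the unknown slope operator of $F^{\otimes b}$. The vanishing of $\tr_FR_M$ makes the $R_i$ orthogonal.
\end{remark}

\prt{4.3} \emph{Example of $k=\Q$.} Let $F$ be the dual lattice of $E$, so that $\mu(E)+\mu(F)=0$. Let $M$ be generated by the identity element of $E\otimes F=\operatorname{End}(E)$. Then $M$ is balanced, and $\mu(M)=-\frac12\log m$. At the other extreme, $M=E\otimes F$ is balanced and gives equality in Proposition~4.2.

The hypothesis cannot be dropped. If $E$ is not semistable and $E_1$ is the first member of its canonical flag, then $M=E_1\otimes F$ has slope greater than $\mu(E)+\mu(F)$. For this $M$ we have $\tr_ER_M=0$, but the $R_i$ all coincide.

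\section*{Section 5---The Main Results}

We prove the conjecture in (5.3) by maximizing $\mumax(E\otimes F)$ over the retracts. Part (5.1) deals with the sets $W_\F$, and (5.2) with the interior. In (5.4) we pass from semistable lattices to arbitrary ones.

\prt{5.1} Let $\mathrm B(m,n)$ be the assertion that $E\otimes F$ is semistable whenever $E$ and $F$ are semistable of degree~0 and of ranks $m$ and $n$. It is symmetric in $m$ and $n$.

\begin{lemma}
Assume $\mathrm B(m',n)$ for all $m'<m$. Let $E$ have rank $m$ and lie in $W_\F$ for a proper flag $\F$. Let $F$ be semistable of rank $n$ and degree~$0$. Then $\mumax(E\otimes F)=0$.
\end{lemma}

\begin{proof}
Write $\F=\{E_j\}$. By Proposition~2.3(i), the quotients $E_j/E_{j-1}$ are semistable of degree~0, and their ranks are less than $m$. Hence the flag $\{E_j\otimes F\}$ has semistable quotients of degree~0. Apply Lemma~1.4(ii).
\end{proof}

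\prt{5.2} Let $\cP$ and $\cP'$ be projective modules of ranks $m$ and $n$.

\begin{lemma}
Suppose that $\mumax(E\otimes F)$, as a function on $X(\cP)\times X(\cP')$, has a local maximum at $(E,F)$. Then every non-zero sublattice $M\subseteq E\otimes F$ of slope $\mumax(E\otimes F)$ is balanced.
\end{lemma}

\begin{proof}
Let $A$ be a self-adjoint operator of trace zero on $E_v$. Define $E(t)$ by replacing the inner product at $v$ with $\langle e^{tA}x,y\rangle$, leaving the other places alone. Since $\det e^{tA}=1$, we have $E(t)\in X(\cP)$. Let $M(t)$ be the module $M$, viewed as a sublattice of $E(t)\otimes F$. For $t$ near $0$,
\[
\mu(M(t))\le\mumax(E(t)\otimes F)\le\mumax(E\otimes F)=\mu(M(0)).
\]
So $\deg M(t)$ has a local maximum at $t=0$.

Let $\{u_i\}$ be an orthonormal basis of $M_v$ for the original product. By (1.2.1),
\begin{align*}
\deg M(t)-\deg M(0)
&=-\frac{d_v}{2d}\log\det\bigl(\langle(e^{tA}\otimes I)u_i,u_j\rangle\bigr)_{i,j}\\
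&=-\frac{d_v}{2d}\,t\,\tr\bigl(\pi_M(A\otimes I)\bigr)+O(t^2).
\end{align*}
Hence $\tr(\pi_M(A\otimes I))=0$. As $\tr A=0$, formula (4.1.1) turns this into $\tr((\tr_FR_M)A)=0$. But $\tr_FR_M$ is itself self-adjoint of trace zero. Taking it for $A$, we find that $\tr_FR_M=0$. Varying $F$ instead of $E$ gives $\tr_ER_M=0$.
\end{proof}

\prt{5.3} Here is the main theorem.

\begin{theorem}
Let $k$ be any number field. If $E$ and $F$ are semistable lattices over its ring of integers, then $E\otimes F$ is semistable.
\end{theorem}

\begin{proof}
Multiplying all the norms of a lattice by a constant does not affect semistability. So it is enough to prove $\mathrm B(m,n)$ for all $m,n\ge1$. We use induction on $m+n$, the case $m=n=1$ being trivial.

Let $\delta$ be the supremum of $\mumax(E\otimes F)$ over all semistable $E$ and $F$ of degree~0 and of ranks $m$ and $n$. Since $\mu(E\otimes F)=0$, we must show that $\delta\le0$. Apply Proposition~2.2 to both factors of a maximizing sequence. By the continuity noted in (2.1), $\delta$ is finite and is attained at a point $(E,F)$ of some $W(\cP)\times W(\cP')$.

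If $E$ or $F$ lies in $W_\F$ for a proper flag $\F$, then $\delta=0$, by Lemma~5.1 and the inductive hypothesis.

Otherwise, Proposition~2.3(ii) shows that $E$ and $F$ are interior points of their retracts. The pair $(E,F)$ is then a local maximum on $X(\cP)\times X(\cP')$. Choose $M\subseteq E\otimes F$ with $\mu(M)=\delta$. By Lemma~5.2, $M$ is balanced. By Proposition~4.2, $\delta\le\mu(E)+\mu(F)=0$.
\end{proof}

\prt{5.4} We deduce that the whole retraction is compatible with tensor products.

\begin{theorem}
Let $E$ and $F$ be non-zero lattices, with canonical flags $\{E_i\}$ and $\{F_j\}$ and with slopes $\alpha_i$ and $\beta_j$.

\textup{(i)} The non-zero members of the canonical flag of $E\otimes F$ are the sublattices
\[
H_\gamma=\sum_{\alpha_i+\beta_j\ge\gamma}E_i\otimes F_j,
\]
where $\gamma$ runs through the numbers $\alpha_i+\beta_j$. The slope belonging to $H_\gamma$ is $\gamma$. In particular,
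\[
\mumax(E\otimes F)=\mumax(E)+\mumax(F).
\]

\textup{(ii)} At every archimedean place, $S_{E\otimes F}=S_E\otimes I+I\otimes S_F$. Hence $r_t(E\otimes F)=r_t(E)\otimes r_t(F)$ for all $t$.
\end{theorem}

\begin{proof}
The quotients of the two flags are projective. We may therefore choose decompositions of $\cO$-modules $E=\bigoplus_i E^{(i)}$ and $F=\bigoplus_j F^{(j)}$ with $E_i=E_{i-1}\oplus E^{(i)}$ and $F_j=F_{j-1}\oplus F^{(j)}$. Since the slopes decrease, $H_\gamma$ is the direct sum of the $E^{(i)}\otimes F^{(j)}$ with $\alpha_i+\beta_j\ge\gamma$. So it is primitive. Define $H_\gamma'$ in the same way with strict inequality; it is the member preceding $H_\gamma$, or $0$. The decompositions show that the natural map
\[
\bigoplus_{\alpha_i+\beta_j=\gamma}(E_i/E_{i-1})\otimes(F_j/F_{j-1})\longrightarrow H_\gamma/H_\gamma' \tag{5.4.1}
\]
is an isomorphism of modules.

At any place, the spaces $\check E_i\otimes\check F_j$ are mutually orthogonal. Those with $\alpha_i+\beta_j\ge\gamma$ span $(H_\gamma)_v$, and those with $\alpha_i+\beta_j>\gamma$ span $(H_\gamma')_v$. Thus both sides of (5.4.1) are identified with the orthogonal sum of the $\check E_i\otimes\check F_j$ with $\alpha_i+\beta_j=\gamma$, and (5.4.1) becomes the identity. It is therefore an isometry when the sum on the left is taken to be orthogonal.

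By Theorem~5.3, each summand on the left is semistable of slope $\gamma$. By Lemma~1.4(ii), so is $H_\gamma/H_\gamma'$. The uniqueness in Theorem~1.3 now gives (i). It follows that $S_{E\otimes F}$ acts on $\check E_i\otimes\check F_j$ by $\alpha_i+\beta_j$, which gives (ii).
\end{proof}

By induction, both theorems hold for any finite number of factors.

\section*{Section 6---Comments and Related Results}

\prt{6.1} Let $k=\Q$ and $s\ge2$. The \emph{capacity} of a tensor $T\in\R^{n_1}\otimes\dots\otimes\R^{n_s}$ is
\[
\capa(T)=\inf\bigl\{\|(g_1\otimes\dots\otimes g_s)T\|^2 : g_i\in\SL_{n_i}(\R)\bigr\}.
\]
Lower bounds for the non-zero capacities of integer tensors are used in the analysis of scaling algorithms. Invariant theory gives a bound which is a negative power of $n_1\cdots n_s$ \cite{BGOWW}. For the related problem of operator scaling, where only two factors are acted on, see \cite{M-S}.

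\begin{corollary}
If $T\in\Z^{n_1}\otimes\dots\otimes\Z^{n_s}$, then either $\capa(T)=0$ or $\capa(T)\ge\max_i n_i$.
\end{corollary}

\begin{proof}
Assume $\capa(T)>0$, and number the factors so that $n_1$ is largest. Fix $g_1,\dots,g_s$. Let $E_i=g_i\Z^{n_i}$, a lattice of degree~0, and let $G=E_2\otimes\dots\otimes E_s$. We view $(g_1\otimes\dots\otimes g_s)T\in E_1\otimes G$ as a linear map $\varphi:\R^{n_1}\to G\otimes\R$. Its Hilbert--Schmidt norm is the length of the tensor, and it carries the dual lattice $E_1^*$ into $G$. We must show that $\|\varphi\|^2\ge n_1$.

For a linear map $\psi$ on $\R^{n_1}$, let $\Delta(\psi)=\det(\psi^*\psi)^{1/2}$ be the product of its singular values. The singular value decomposition and the inequality of arithmetic and geometric means give
\[
\inf_{h\in\SL_{n_1}(\R)}\|\psi h\|^2=n_1\,\Delta(\psi)^{2/n_1}. \tag{6.1.1}
\]
Since $\capa(T)>0$, it follows that $\varphi$ is injective. Let $M=\varphi(E_1^*)\subseteq G$. As $E_1^*$ has covolume~1, we have $\Delta(\varphi)=\covol(M)$. By (6.1.1) and Lemma~3.1, it is enough to show that $w(M)\le0$.

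By Theorem~5.4(ii), $\exp(-tS_G)$ is the tensor product of the operators $\exp(-tS_{E_i})$ for $i\ge2$. These have determinant~1, by (2.4.1). Applying (6.1.1) to $\psi=\exp(-tS_G)\varphi$, we get
\[
\capa(T)\le n_1\covol\bigl(\exp(-tS_G)M\bigr)^{2/n_1}\qquad\text{for all }t. \tag{6.1.2}
\]
Let $G$ have canonical flag $\{G_j\}$ and slopes $\mu_j$. For $t\ge0$ and $x\in G_j$, we have $\|\exp(-tS_G)x\|\le e^{-t\mu_j}\|x\|$. Choose a basis of $M$ adapted to the sublattices $M\cap G_j$. Hadamard's inequality then gives
\[
\covol\bigl(\exp(-tS_G)M\bigr)\le Ce^{-t\,w(M)}\qquad(t\ge0),
\]
with $C$ independent of $t$. If $w(M)$ were positive, (6.1.2) would force $\capa(T)=0$.
\end{proof}

The bound is attained. For example, view the identity map of $\Z^m\otimes\Z^n$ as a tensor in $\Z^{mn}\otimes\Z^m\otimes\Z^n$. By (6.1.1) its capacity is exactly $mn$.

\prt{6.2} Let $k$ be arbitrary again, and let $1\le q\le\rk E$. The map $\bigwedge^qE\to E^{\otimes q}$ which sends $x_1\wedge\dots\wedge x_q$ to $\sum_\sigma\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\otimes\dots\otimes x_{\sigma(q)}$ multiplies all norms by $\sqrt{q!}$. So Theorem~5.4 gives
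\[
\mumax\Bigl(\bigwedge\nolimits^qE\Bigr)\le q\,\mumax(E)+\tfrac12\log q!\,.
\]
The error term does not depend on the rank of $E$; compare the bounds in \cite{G-R}. We do not know whether it can be removed. For $q\ge2$ the image of $\bigwedge^qE$ has smaller slope than $E^{\otimes q}$, so its semistability does not follow formally from that of $E^{\otimes q}$.

\end{document}
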